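\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\diag}{diag}
\newcommand{\NP}{Nguy$\tilde{\hat{\mathrm{e}}}$n Phan}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title[Action dimension in nonpositive curvature]{Action dimension of finite volume, nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a complete $n$-manifold of finite volume and bounded nonpositive curvature that does not have arbitrarily short closed geodesics. The last condition is automatic in bounded negative curvature. We prove that $\pi_1M$ does not act properly on any contractible manifold of dimension less than $n$, and that $M$ cannot be homotoped into its end. For these manifolds, this answers a question and proves a conjecture of Avramidi, \NP{} and Wu. The first statement extends the theorem of Bestvina and Feighn on lattices. It also holds for coarse embeddings into uniformly contractible manifolds, so $n$ is a quasi-isometry invariant of $\pi_1M$. Everything follows from a homology vanishing theorem for pairs of points in the universal cover, which we prove by collapsing the two points in turn.
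\end{abstract}
\maketitle

\section*{Introduction}
Let $M$ be a connected, complete Riemannian $n$-manifold of finite volume with sectional curvature $-1\leq K\leq 0$, and let $\Gamma=\pi_1M$. If $M$ is closed, then $n$ is the cohomological dimension of $\Gamma$. Otherwise the cohomological dimension is smaller, as small as $n/2$ for a product of punctured surfaces, and it is not clear that $\Gamma$ remembers $n$ at all. The natural candidate for recovering $n$ is the {\it action dimension} of $\Gamma$, the least dimension of a contractible manifold on which $\Gamma$ acts properly discontinuously.

\begin{question}[Avramidi, \NP, Wu \cite{ANW}]\label{mainquestion}
If $\Gamma$ is finitely generated, is its action dimension equal to $n$?
\end{question}

For locally symmetric $M$ the answer is yes, by a theorem of Bestvina and Feighn \cite{BF}. The paper \cite{ANW} gives the same answer when $n\leq 3$, when the universal cover is a visibility manifold, and when $n=4$ and $K<0$. It also conjectures that a tame\footnote{That is, homeomorphic to the interior of a compact manifold with boundary.} $M$ can never be homotoped into its end. This problem is raised again in \cite[6.7]{A}, and in \cite{AN2} it is proposed as the replacement for a conjecture of Farb that is disproved there. It is known for locally symmetric manifolds by work of Pettet and Souto \cite{PS}, and in the low dimensional cases above \cite{ANW}. Both statements need the lower curvature bound, since the product of a closed hyperbolic surface with a line carries a complete, finite volume metric of negative curvature \cite{NP}.

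We settle both problems in all dimensions under the following hypothesis.
\begin{itemize}
\item[$(\star)$] $M$ is a connected, noncompact, complete Riemannian $n$-manifold of finite volume with $-1\leq K\leq 0$, and the lengths of its closed geodesics have a positive lower bound.
\end{itemize}
This is the setting of the half dimensional collapse theorem of Avramidi and \NP{} \cite{AN1}. The condition on closed geodesics always holds when $-1\leq K<0$ and when $M$ is locally symmetric (see \cite{G} and the introduction of \cite{AN1}). By a theorem of Gromov and Schroeder \cite[Appendix 2]{BGS}, a manifold satisfying $(\star)$ is diffeomorphic to the interior of a compact manifold with boundary. So we can write $M=\overline M\cup(\partial M\times[0,\infty))$, where $\overline M$ is a {\it compact core} with boundary $\partial M$.

\begin{theorem}\label{actiontheorem}
Suppose $M$ satisfies $(\star)$. If $\Gamma$ acts properly discontinuously on a contractible manifold $W$, then $\dim W\geq n$. Thus the action dimension of $\Gamma$ is $n$, and $M$ is not homotopy equivalent to a manifold of smaller dimension.
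\end{theorem}

\begin{theorem}\label{coretheorem}
Suppose $M$ satisfies $(\star)$. Then the image of every map $\overline M\to M$ homotopic to the inclusion meets $\overline M$. In particular, $M$ cannot be homotoped into its end.
\end{theorem}

\begin{remark}
In bounded negative curvature these are complete solutions. In nonpositive curvature we do not treat manifolds with arbitrarily short closed geodesics. We do not know whether such a manifold can be tame, or can have a finitely generated fundamental group. See section \ref{questions}.
\end{remark}

Both theorems come from one vanishing result. Let $X$ be the universal cover of $M$, let $T\subset X$ be the inverse image of $\overline M$, and let $E=X\setminus T$ be the inverse image of the end. The group $\Gamma$ acts diagonally on the pair
$$(X,E)\times(X,E)=(X\times X,\ E\times X\cup X\times E),$$
and we write $H^\Gamma_*$ for the homology of the quotient.

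\begin{theorem}\label{maintheorem}
Suppose $M$ satisfies $(\star)$. Then for every $\Z\Gamma$-module $V$,
\begin{equation}\label{mainequation}
H^\Gamma_{>n}\big((X,E)\times(X,E);V\big)=0.
\end{equation}
Equivalently, by Poincar\'e duality, $H_c^{<n}((T\times T)/\Gamma;V)=0$.
\end{theorem}

\begin{example}
Take $V=k\Gamma$ for a field $k$. Then (\ref{mainequation}) and the K\"unneth formula give $H_i(X,E;k)=0$ for $2i>n$. So the reduced homology of $E$ vanishes in degrees $\geq\lfloor n/2\rfloor$. This is the homology vanishing theorem of \cite{AN1}, which sharpened the bound $n-2$ of \cite{A}. For $V=\Z$ the theorem says that $H^{<n}(\Gamma\times\Gamma;\Z\Gamma)=0$, where the two factors act on the group ring from the two sides. Our applications use the module of all functions $\Gamma\to\Z/2$.
\end{example}

\subsection*{Applications}
What we actually deduce from Theorem \ref{maintheorem} is a statement that involves neither a group action on $W$ nor its contractibility.

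\begin{theorem}\label{fibretheorem}
Suppose $M$ satisfies $(\star)$. If $W$ is a topological manifold and $g:T\to W$ is a continuous map whose fibres have uniformly bounded diameter in $X$, then $\dim W\geq n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{actiontheorem}]
Since $T$ is a free $\Gamma$-complex and $W$ is contractible, there is an equivariant map $g:T\to W$. Write $T=\Gamma T_0$ with $T_0$ compact. Only finitely many translates of $g(T_0)$ meet $g(T_0)$, so the fibres of $g$ are uniformly bounded and Theorem \ref{fibretheorem} applies.
\end{proof}

\begin{corollary}
Suppose $M$ satisfies $(\star)$. Then $\Gamma$ does not coarsely embed in a uniformly contractible\footnote{For every $r$ there is an $R$ such that each $r$-ball contracts in the concentric $R$-ball.} manifold of dimension less than $n$. If $M'$ also satisfies $(\star)$ and $\pi_1M$ coarsely embeds in $\pi_1M'$, then $\dim M\leq\dim M'$. In particular, the dimensions are equal if the two groups are quasi-isometric.
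\end{corollary}
\begin{proof}
Lift a triangulation of $\overline M$ to $T$. A coarse embedding of $\Gamma$ gives one of the vertex set. Uniform contractibility extends it, one skeleton at a time, to a continuous map under which the simplices have uniformly bounded images. Its fibres are uniformly bounded. For the second statement, compose with an orbit map of $\pi_1M'$ in the universal cover of $M'$.
\end{proof}

\subsection*{Methods}
Near each point far out in the end there is an abelian group generated by small isometries. Its rank gives two opposite bounds on dimension. The region where the rank is {\it at most} $r$ can be collapsed to an $r$-dimensional cone, because a chain of groups with growing ranks has at most $r$ members. The region where the rank is {\it at least} $r$ behaves homologically like a space of dimension $n-r$, because $\Z^r$ acts on it homotopically trivially. Both observations go back to \cite{A}.

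The new idea is to use one bound on each point of a pair. Suppose a cycle of degree greater than $n$ has its first point in the region of rank at most $r$. Since $r+(n-r)=n$, the cycle can be moved so that its second point lies in the region of rank at most $r-1$. We lose control of the first point in the process, but we no longer need it. We exchange the two points and repeat, until nothing is left.

We borrow several other ideas. The complex of abelian groups, its map to the sphere at infinity by circumcenters, and the use of centralizers to show that rays diverge are adapted from \cite{AN1}. Our commuting small elements are a discrete version of the $F$-structures of Cheeger and Gromov \cite{CG}. The passage from pairs of points to action dimension is a form of the van Kampen obstruction, which was brought into group theory by Bestvina, Kapovich and Kleiner \cite{BKK}; see \cite{Y,Ba} for coarse versions. Unlike \cite{BF}, we do not construct an obstructor complex.

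\subsection*{An illustrative example}
Here is the argument, informally, for a $3$-cycle when $M$ is a hyperbolic surface and $E$ is a union of horoballs. The first point collapses to a cone with one edge for each parabolic fixed point $\xi$. Over this edge, the second point traces out a relative $2$-cycle in the annulus $X/\Gamma_\xi$. Draw a horocycle just outside each horoball. All but one of them become properly embedded lines in the annulus, and a compact $2$-cycle can be moved off these lines. The exception is the horocycle centered at $\xi$, which closes up. Near it the two points belong to the same cusp, and the first one can be moved into the end. What remains of the cycle has its second point in the thick part, which collapses to the cone point. This leaves a $3$-cycle in a surface.

\subsection*{The general argument}
In general, the stabilizer of the collapsed first point may meet the abelian group at the second point, and the dimension count then fails. If the intersection contains a parabolic element, we use it to move the first point into the end, as in the example. However, a product of small parabolic elements can be semisimple, and a semisimple element is of no use for this. We therefore measure ranks {\it modulo semisimple elements}. To do so we need a point at infinity, attached to an abelian group, that does not change when semisimple elements are added to the group. This is Proposition \ref{center}.

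\subsection*{Contents}
Section \ref{geometry} constructs the points at infinity and the commuting small elements. Section \ref{topology} contains the homological tools. Section \ref{complex} describes the collapse. Theorem \ref{maintheorem} is proved in section \ref{mainsection}, and Theorems \ref{coretheorem} and \ref{fibretheorem} in section \ref{diagonal}. We end with some questions.

\section{Nonpositively curved geometry}\label{geometry}
From now on $M$ satisfies $(\star)$. The standard facts used in this section can be found in \cite{BGS} and \cite{BH}.

\subsection{Notation}
The group $\Gamma$ is torsionfree. For $\gamma\in\Gamma$, the displacement function $d_\gamma(x)=d(x,\gamma x)$ is convex, and we denote its infimum by $|\gamma|$. The element $\gamma$ is {\it semisimple} if the infimum is attained, and {\it parabolic} otherwise.

A Busemann function $b_\xi$ of a point $\xi\in\partial_\infty X$ is convex, and $-\nabla b_\xi(x)$ is the unit vector at $x$ pointing to $\xi$. This vector depends continuously on $(\xi,x)$. Here, and whenever we take limits or closures, $\partial_\infty X$ has the cone topology. Let $\phi^t_\xi(x)$ be the point at distance $t\geq0$ on the ray from $x$ to $\xi$. The map $\phi_\xi^t$ is $1$-Lipschitz, and $\gamma\phi^t_\xi=\phi^t_{\gamma\xi}\gamma$.

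The angular metric $\angle(\xi,\eta)=\sup_x\angle_x(\xi,\eta)$ makes $\partial_\infty X$ a complete CAT(1) space. Hence a nonempty subset of circumradius less than $\pi/2$ has a unique circumcenter \cite[II.9.13, II.2.7]{BH}.

\subsection{Sublevel sets}
We write $\pi_D$ for the closest point projection to a nonempty closed convex set $D$. It is $1$-Lipschitz.

\begin{lemma}\label{projection}
Let $D=\{d_a\leq c\}$ be nonempty, and let $Y$ be a nonempty, closed, convex, $a$-invariant set. Then $\pi_D(Y)\subset Y$. Consequently, finitely many nonempty sublevel sets of commuting elements have a common point.
\end{lemma}
\begin{proof}
Let $y\in Y$ and $z=\pi_D(y)$. The map $\pi_Y$ commutes with $a$, so $\pi_Y(z)\in D$. Also $d(y,\pi_Y(z))\leq d(y,z)$. Thus $\pi_Y(z)=z$. The last statement follows by induction, taking for $Y$ the intersection of all the sets but one.
\end{proof}

\begin{lemma}\label{cocompact}
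Let $Z$ be the centralizer in $\Gamma$ of the elements $g_1,\dots,g_l\in\Gamma$, and let $R>0$. Then the set $\{x\in T\mid d_{g_i}(x)\leq R\text{ for all }i\}$ is compact modulo $Z$. In particular, if $u$ is parabolic then $\{d_u\leq|u|+\eta\}\subset E$ for some $\eta>0$.
\end{lemma}
\begin{proof}
Write $T=\Gamma T_0$ with $T_0$ compact. If $\gamma T_0$ meets the set, then each $\gamma^{-1}g_i\gamma$ moves a point of $T_0$ by at most $R$. This leaves finitely many possibilities for the tuple $(\gamma^{-1}g_i\gamma)_i$, so $\gamma$ lies in one of finitely many cosets $Z\gamma_k$. This proves the first statement. It follows that $d_u$ attains a minimum on $T$, and this minimum is greater than $|u|$.
\end{proof}

\subsection{Parabolic rank}\label{parabolicrank}
Let $u\neq1$ be semisimple. The set where $d_u$ is minimal splits as $\Min(u)=\R\times Q$, and $u$ acts on it by a translation of the first factor. An element $a$ commuting with $u$ preserves $\Min(u)$ and acts on it as a translation by some $t_a$ times an isometry $a_Q$ of $Q$ \cite[II.6.8]{BH}. So
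\begin{equation}\label{splitting}
d_a^2=t_a^2+d_{a_Q}^2\quad\text{on }\Min(u),\qquad\text{and}\qquad(au)_Q=a_Q.
\end{equation}
Projecting to $\Min(u)$ does not increase $d_a$. Hence $d_a$ has infimum $|a|$ on $\Min(u)$, and $a$ is semisimple if and only if $a_Q$ is, if and only if $au$ is. Recall also that nonzero powers of a parabolic element are parabolic \cite[II.6.8]{BH}.

It follows that the semisimple elements of a finitely generated abelian group $A<\Gamma$ form a subgroup $A^{ss}$. We call
$$\rho(A)=\rank(A/A^{ss})$$
the {\it parabolic rank} of $A$. It is at most $n$, and it is positive exactly when $A$ contains a parabolic element. If $A<A'$ then $A/A^{ss}$ embeds in $A'/(A')^{ss}$, so $\rho(A)\leq\rho(A')$.

\subsection{A point at infinity that ignores semisimple elements}
Let $a$ be parabolic and put $D_c=\{d_a\leq c\}$. As $c$ decreases to $|a|$, the point $\pi_{D_c}(x)$ leaves every compact set. Let $\Theta(a)\subset\partial_\infty X$ be its set of accumulation points (compare \cite[3.9]{BGS}). This set is nonempty. It does not depend on $x$, because the projections are $1$-Lipschitz.

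\begin{lemma}\label{theta}
Let $a$ be parabolic.
\begin{enumerate}
\item If $\xi\in\Theta(a)$, then $b_\xi$ is invariant under every $g$ that commutes with $a$.
\item $\Theta(a)\subset\partial_\infty Y$ for every nonempty, closed, convex, $a$-invariant set $Y$.
\item If $u$ is semisimple and commutes with $a$, then $\Theta(au)=\Theta(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose $\pi_{D_{c_i}}(x)\to\xi$. The functions $h_i=d(\cdot,D_{c_i})$ are $g$-invariant. Outside $D_{c_i}$, the vector $-\nabla h_i(y)$ is the unit vector pointing to $\pi_{D_{c_i}}(y)$, so $\nabla h_i\to\nabla b_\xi$ pointwise. Integrating along the segment $[x,gx]$, which misses $D_{c_i}$ for large $i$, gives $b_\xi(gx)=b_\xi(x)$.

(2) Take $x\in Y$ and use Lemma \ref{projection}.

(3) We may assume $u\neq1$. Take $x\in\Min(u)$. By Lemma \ref{projection}, $\pi_{D_c}(x)$ is the projection of $x$ to $D_c\cap\Min(u)$. By (\ref{splitting}), these intersections are the sets $\R\times\{d_{a_Q}\leq c'\}$, with $c'$ decreasing to $|a_Q|$. The element $au$ gives the same sets.
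\end{proof}

\begin{proposition}\label{center}
Let $\kappa=1/(2\sqrt{n+1})$. To every finitely generated abelian group $A<\Gamma$ with $\rho(A)\geq1$ one can assign a nonempty set $\Theta(A)\subset\partial_\infty X$ and a point $\zeta_A\in\partial_\infty X$ with the following properties.
\begin{enumerate}
\item $\zeta_{\gamma A\gamma^{-1}}=\gamma\zeta_A$ for all $\gamma\in\Gamma$.
\item If $A<A'$ then $\Theta(A)\subset\Theta(A')$. If also $\rho(A)=\rho(A')$, then $\zeta_A=\zeta_{A'}$.
\item If $\xi\in\Theta(A)$, then $b_\xi$ is invariant under the centralizer of $A$.
\item If $\xi\in\Theta(A)$, then $b_\xi(\phi^t_{\zeta_A}(x))\leq b_\xi(x)-\kappa t$ for all $x\in X$ and $t\geq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $m\geq1$, let $\Theta_m(A)$ be the closure of the union of the sets $\Theta(a^m)$ over all parabolic $a\in A$. These sets are compact and nonempty, and $\Theta_{km}(A)\subset\Theta_m(A)$. So
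$$\Theta(A)=\bigcap_m\Theta_m(A)$$
is compact and nonempty. It is equivariant and monotone in $A$. Suppose $A<A'$ have the same parabolic rank. Then $A\cdot(A')^{ss}$ has some finite index $k$ in $A'$. For parabolic $a'\in A'$ we can write $(a')^k=au$, with $a\in A$ parabolic and $u\in(A')^{ss}$. Lemma \ref{theta}(3) gives $\Theta((a')^{km})=\Theta(a^m)$. Hence $\Theta_{km}(A')\subset\Theta_m(A)$ for all $m$, and so $\Theta(A')=\Theta(A)$. Property (3) follows from Lemma \ref{theta}(1), since $b_\xi(gx)-b_\xi(x)$ is continuous in $\xi$.

We claim that $\Theta(A)$ has circumradius at most $\arccos\kappa<\pi/2$. Given this, let $\zeta_A$ be its circumcenter. Then (1) and (2) hold by the previous paragraph. Property (4) holds because along a ray to $\zeta_A$ the derivative of $b_\xi$ at a point $y$ is $-\cos\angle_y(\xi,\zeta_A)\leq-\kappa$.

To prove the claim, let $\xi,\xi'\in\Theta(A)$. Every horoball centered at $\xi$ is $A$-invariant by (3), so its boundary at infinity contains $\xi'$ by Lemma \ref{theta}(2). Thus $b_\xi$ does not increase along rays to $\xi'$. In other words, at any point $x$ the unit vectors $e_\xi=-\nabla b_\xi(x)$, $\xi\in\Theta(A)$, have nonnegative inner products. Let $w$ be the shortest vector in their convex hull. By Carath\'eodory's theorem $w=\sum_{i=0}^ns_ie_{\xi_i}$ with $s_i\geq 0$ and $\sum s_i=1$, so $|w|^2\geq\sum s_i^2\geq4\kappa^2$. Since $w$ is shortest,
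$$\langle w/|w|,e_\xi\rangle\geq|w|\geq2\kappa\qquad\text{for all }\xi\in\Theta(A).$$
By compactness of $\Theta(A)$, a short motion from $x$ in the direction $w$ decreases all these $b_\xi$ at rate at least $3\kappa/2$.

Normalize the $b_\xi$ to vanish at a point $x_0$, and let $h=\max_{\xi\in\Theta(A)}b_\xi$. We have shown that $h+\kappa\,d(x_0,\cdot)$ has no local minimum. So for every $R$ there is a point $x_R$ at distance $R$ from $x_0$ with $h(x_R)\leq-\kappa R$. A subsequence of the segments $[x_0,x_R]$ converges to a ray $c$, and convexity gives $h(c(t))\leq-\kappa t$. Along any ray asymptotic to $c$, each $b_\xi$ is convex and bounded above by a constant minus $\kappa t$, so its initial derivative is at most $-\kappa$. Thus $\angle(\xi,c(\infty))\leq\arccos\kappa$ for all $\xi\in\Theta(A)$, as claimed.
\end{proof}

\subsection{Small commuting elements}
We measure an isometry on a ball instead of at a point. Put
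$$\|\gamma\|_x=\max\{d_\gamma(y)\mid d(x,y)\leq10\}.$$
Then $\|\gamma^{-1}\|_x=\|\gamma\|_x$ and $\|\gamma\gamma'\|_x\leq\|\gamma\|_x+\|\gamma'\|_x$.

\begin{lemma}\label{norm}\leavevmode
\begin{enumerate}
\item There is a constant $C\geq1$ such that $\|\gamma\|_{x'}\leq C\|\gamma\|_x$ whenever $d(x,x')\leq20$.
\item Let $\varepsilon>0$. For every $x$ outside the inverse image of some compact subset of $M$, there is a $\gamma\neq1$ with $\|\gamma\|_x<\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $d(x,z)\leq30$, and let $y$ lie one third of the way from $x$ to $z$. Let $x_s$ and $y_s$, $s\in[0,1]$, be the geodesics from $x$ to $\gamma x$ and from $y$ to $\gamma y$. Let $c_s$ be the geodesic with $c_s(0)=x_s$ and $c_s(1)=y_s$. By convexity it has speed at most $10$. The path $c_s(3)$ joins $z$ to $\gamma z$. So it is enough to bound the Jacobi field $J=\partial_sc_s$ at time $3$ by a multiple of $|J(0)|+|J(1)|$. Write $J=J_1+J_2$ with $J_1'(0)=0$ and $J_2(0)=0$. Since the curvature is bounded, $J_1$ and $J_2$ are bounded on $[0,3]$ by fixed multiples of $|J(0)|$ and $|J_2'(0)|$. Since it is nonpositive, $|J_2'(0)|\leq|J_2(1)|\leq|J(1)|+|J_1(1)|$.

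(2) By volume comparison, balls of radius $11$ in $X$ are uniformly totally bounded. So there is an $m$, independent of $x$, such that among any $m+1$ maps $\overline B(x,10)\to\overline B(x,11)$ that are $1$-Lipschitz, two are at uniform distance less than $\varepsilon$. Since $M$ has finite volume, outside the inverse image of a compact set there is a $\gamma\neq1$ with $d_\gamma(x)<1/m$. Applying the above to $1,\gamma,\dots,\gamma^m$ gives $\|\gamma^{k}\|_x<\varepsilon$ for some $k\geq1$.
\end{proof}

Fix a number $0<\delta\leq(n+1)^{-3}$ that is smaller than the length of every closed geodesic, and smaller than $d_\gamma(x)$ for all $x\in T$ and $\gamma\neq1$. Thus
\begin{equation}\label{delta}
\text{if }\gamma\neq1\text{ and }d_\gamma(x)<\delta,\text{ then }\gamma\text{ is parabolic and }x\in E.
\end{equation}

\begin{proposition}\label{marks}
Let $E'\subset E$ be the inverse image of $\partial M\times(t,\infty)$, for $t$ sufficiently large. Then there is a locally finite, $\Gamma$-invariant set $P\subset X$, and there are parabolic elements $a_p\in\Gamma$ for $p\in P$, such that
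\begin{itemize}
\item $d(y,P)<1$ for all $y\in E'$,
\item $a_{\gamma p}=\gamma a_p\gamma^{-1}$ and $\|a_p\|_p<\delta$, and
\item $a_p$ and $a_q$ commute whenever $d(p,q)\leq20$.
\end{itemize}
\end{proposition}
\begin{proof}
By the Margulis lemma \cite{BGS}, there are constants $\mu$ and $I$ such that the elements moving any given point less than $\mu$ generate a group with a normal nilpotent subgroup of index at most $I$. So for $\varepsilon\leq\mu$ the group
$$N_x(\varepsilon)=\langle\gamma^{I!}\mid\|\gamma\|_x<\varepsilon\rangle$$
is finitely generated, torsionfree and nilpotent. It acts freely and properly on $X$, so its Hirsch length is at most $n$, and hence so is its nilpotency class. Put $\varepsilon_0=\min\{\mu,\delta/(3^nI!)\}$ and $\varepsilon_k=\varepsilon_0C^{-k}$. By Lemma \ref{norm}(2), for large $t$ we have $N_x(\varepsilon_n)\neq1$ for all $x\in E'$. Let $P$ be the inverse image of a maximal $1$-separated subset of $E'/\Gamma\subset M$.

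Let $p\in P$. The $n+1$ groups $N_p(\varepsilon_0)\supset\dots\supset N_p(\varepsilon_n)$ have Hirsch lengths between $1$ and $n$. So there is a $k=k(p)$ for which $N_p(\varepsilon_{k+1})$ has finite index in $N_p(\varepsilon_k)$. Start with a nontrivial generator of $N_p(\varepsilon_{k+1})$, and keep taking commutators with generators for as long as the result can be made nontrivial. After at most $n-1$ steps we reach a central element $a_p\neq1$ of word length at most $3^n$. Then $\|a_p\|_p<\delta$, so $a_p$ is parabolic. Roots are unique in a torsionfree nilpotent group, so $a_p$ is central in $N_p(\varepsilon_k)$ as well. We make these choices for one point in each orbit and extend them equivariantly.

Finally, suppose $d(p,q)\leq20$ and, say, $k(p)\leq k(q)$. By Lemma \ref{norm}(1),
$$a_q\in N_q(\varepsilon_{k(q)+1})\subset N_p(\varepsilon_{k(q)})\subset N_p(\varepsilon_{k(p)}),$$
and $a_p$ is central in the last group.
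\end{proof}

We fix $E'$, $P$ and the $a_p$ for the rest of the paper.

\section{Algebraic topology}\label{topology}
\subsection{Conventions}
If $\Gamma$ acts by covering translations on a pair of spaces, then $H_*^\Gamma$ with coefficients in $V$ is the homology of $C_*\otimes_\Gamma V$, where $C_*$ is the singular chain complex of the pair. A chain in this complex is supported on the $\Gamma$-orbit of a compact set.

We write $H_c^*$ for sheaf cohomology with compact supports. For a closed subset $F$ of an $m$-manifold $N$ and a local system $V$, Poincar\'e--Alexander duality \cite[V.9]{Br} says that
\begin{equation}\label{duality}
H_q(N,N\setminus F;V)\cong H_c^{m-q}(F;V'),
\end{equation}
where $V'$ is $V$ twisted by the orientation character. Passing to a smaller $F$ corresponds to restriction on the right. With $N=(X\times X)/\Gamma$, which is orientable, this gives the equivalence stated in Theorem \ref{maintheorem}.

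We will twice use the following elementary fact.
\begin{itemize}
\item[(F)] Consider abelian groups with filtrations of length $l$, and filtered maps that are zero on the associated graded groups. Then any composite of $l$ such maps is zero.
\end{itemize}

\subsection{Local vanishing}
The next lemma is a relative of the local vanishing lemma of \cite{A}. We say that commuting elements $a_1,\dots,a_r$ are {\it independent modulo} a subgroup $H$ if $a_1^{m_1}\cdots a_r^{m_r}\in H$ only when all the $m_l$ are zero.

\begin{lemma}\label{localvanishing}
Let $H<\Gamma$, and let $a_1,\dots,a_r\in\Gamma$ commute with each other and with $H$ and be independent modulo $H$. Let $F_0\supset\dots\supset F_r$ be closed subsets of $X$ that are invariant under $H$ and all the $a_l$. Suppose that for $1\leq l\leq r$ and $y\in F_l$, the segment $[y,a_ly]$ has length at most $1$ and lies in $F_{l-1}$. Then for every $H$-module $V$ the restriction
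$$H_c^i(F_0/H;V)\to H^i_c(F_r/H;V)$$
is zero for $i<r$.
\end{lemma}
\begin{proof}
The group $H_l=\langle H,a_1,\dots,a_l\rangle$ is isomorphic to $H\times\Z^l$. We make $V$ an $H_l$-module by letting $\Z^l$ act trivially. For a closed, $H_l$-invariant set $F$, the map $\pi:F/H_{l-1}\to F/H_l$ is an infinite cyclic cover. The exact sequence of sheaves $0\to\pi_!\pi^*V\xrightarrow{a_l^*-1}\pi_!\pi^*V\to V\to0$ gives the Wang sequence
$$H_c^{k-1}(F/H_l;V)\xrightarrow{\ \partial\ }H_c^k(F/H_{l-1};V)\xrightarrow{a_l^*-1}H_c^k(F/H_{l-1};V),$$
which is natural under restriction.

The segments $[y,a_ly]$ give an $H_{l-1}$-equivariant homotopy from the inclusion $F_l\to F_{l-1}$ to the map $a_l:F_l\to F_{l-1}$. It moves points a bounded distance, so it is proper modulo $H_{l-1}$. Therefore the restriction to $F_l$ of any class on $F_{l-1}/H_{l-1}$ is fixed by $a_l^*$, and so lies in the image of $\partial$.

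Starting from $c_0\in H_c^i(F_0/H;V)$, we find in turn classes $c_l\in H_c^{i-l}(F_l/H_l;V)$ such that $\partial c_l$ is the restriction of $c_{l-1}$. By naturality, the restriction of $c_0$ to $F_r/H$ is $\partial^rc_r$. But $c_r$ has negative degree, so it is zero.
\end{proof}

\subsection{Mayer--Vietoris for closed covers}
Let $G<\Gamma$ act on a set $\mathcal I$. Let $\{F_{\mathbf a}\}_{\mathbf a\in\mathcal I}$ be a locally finite family of closed subsets of $X$ with $gF_{\mathbf a}=F_{g\mathbf a}$, and let $F$ be its union. For $\alpha=(\mathbf a_0,\dots,\mathbf a_k)\in\mathcal I^{k+1}$, put $F_\alpha=F_{\mathbf a_0}\cap\dots\cap F_{\mathbf a_k}$ and let $G_\alpha$ be the stabilizer of $\alpha$. There is a first quadrant spectral sequence
\begin{equation}\label{mv}
E_1^{k,i}=\bigoplus_{\alpha\in\mathcal I^{k+1}/G}H_c^i(F_\alpha/G_\alpha;V)\implies H_c^{k+i}(F/G;V),
\end{equation}
which is natural under shrinking the sets $F_{\mathbf a}$. Indeed, the map $(\coprod_{\alpha\in\mathcal I^{k+1}} F_\alpha)/G\to F/G$ is locally a finite disjoint union of closed embeddings. As $k$ varies, the direct images of $V$ under these maps form a resolution of $V$, since on each stalk they form the ordered cochain complex of a finite simplex.

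\section{A complex of abelian groups}\label{complex}
\subsection{The complex and its cone}
For a finitely generated abelian group $A<\Gamma$ with $\rho(A)\geq1$, let $v(A)$ be the pair $(\rho(A),\zeta_A)$. These pairs are the vertices of a simplicial complex $\Delta$ whose simplices are the sets $\{v(A_1),\dots,v(A_k)\}$ coming from chains $A_1<\dots<A_k$. We call $\rho(A)$ the {\it rank} of the vertex $v(A)$. Let $B$ be the cone on $\Delta$. We give the cone point rank zero and denote it by $v(1)$, so that it corresponds to the trivial group. Let $\Delta_r$ and $B_r$ be the subcomplexes of $\Delta$ and $B$ spanned by the vertices of rank at most $r$.

By Proposition \ref{center}, the group $\Gamma$ acts on $B$ preserving ranks, and distinct vertices of a simplex have distinct ranks. This has the following consequences.
\begin{itemize}
\item $\dim B_r\leq r$, and $B_n=B$.
\item The stabilizer $\Gamma_\sigma$ of a simplex $\sigma$ fixes it pointwise.
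\item The simplex of a chain $A_1<\dots<A_k$ is fixed by $A_k$, since $A_k$ centralizes each $A_i$.
\end{itemize}

\subsection{Flowing into the end}
Write a point of $B$ in barycentric coordinates as $v=s_0v(1)+\sum_{i=1}^ks_iv(A_i)$, with the vertices listed by increasing rank. For $t\geq0$, define
$$\Phi_v^t=\phi_{\zeta_{A_k}}^{ts_k}\circ\dots\circ\phi_{\zeta_{A_1}}^{ts_1}:X\to X.$$
The point $\Phi_v^t(x)$ is continuous in $(v,t,x)$. The map $\Phi^t_v$ is $1$-Lipschitz, $\Phi^0_v$ is the identity, and $\gamma\Phi_v^t=\Phi^t_{\gamma v}\gamma$. Hence
\begin{equation}\label{shrink}
d_\gamma(\Phi_v^t(x))\leq d_\gamma(x)\qquad\text{if }\gamma v=v.
\end{equation}

\begin{lemma}\label{divergence}
Let $K\subset\Delta\times X$ be compact. If $t$ is large enough, then $\Phi_v^t(x)\in E$ for all $(v,x)\in\Gamma K$.
\end{lemma}
\begin{proof}
By equivariance we need only consider $(v,x)\in K$. We may assume that $v$ lies in the closed simplex of a single chain $A_1<\dots<A_k$. Let $g_1,\dots,g_l$ generate $A_1$, and pick $\xi\in\Theta(A_1)$. By (\ref{shrink}), there is an $R$ such that all the points $\Phi_v^t(x)$ lie in $Y=\bigcap_i\{d_{g_i}\leq R\}$. By Lemma \ref{cocompact} and Proposition \ref{center}(3), the function $b_\xi$ is bounded on $Y\cap T$. On the other hand, $\xi\in\Theta(A_i)$ for every $i$, and $s_1+\dots+s_k=1$. So Proposition \ref{center}(4) gives $b_\xi(\Phi_v^t(x))\leq b_\xi(x)-\kappa t$. For large $t$, the point $\Phi^t_v(x)$ is therefore not in $T$.
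\end{proof}

\subsection{Collapsing to the cone}
For $y\in X$ and $s\leq10$, let
$$A(y,s)=\langle a_p\mid p\in P,\ d(p,y)\leq s\rangle.$$
This is a finitely generated abelian group. It grows with $s$, and it is either trivial or has positive parabolic rank. Define
$$U=\{y\mid d(y,P)<2\},\qquad L_r=\{y\mid\rho(A(y,3))\leq r\}.$$
These sets are $\Gamma$-invariant. They are open, since $A(y',3)\subset A(y,3)$ for all $y'$ near $y$. We have $L_{-1}=\emptyset$ and $L_n=X$, and (\ref{delta}) gives $E'\subset U\subset E$.

Averaging in barycentric coordinates gives an equivariant map
$$\lambda:X\to B,\qquad\lambda(y)=\int_2^3v(A(y,s))\,ds.$$
It is continuous. Indeed, locally only finitely many $p$ are involved, and $A(y,s)=A(y',s)$ unless $s$ lies between $d(p,y)$ and $d(p,y')$ for one of them.

\begin{lemma}\label{collapse}
The map $\lambda$ sends $(L_r,L_r\cap U)$ to $(B_r,\Delta_r)$. If $x\in U$, then $\Phi^t_{\lambda(x)}(x)\in E$ for all $t\geq0$.
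\end{lemma}
\begin{proof}
Clearly $\lambda(L_r)\subset B_r$. If $x\in U$, pick $p\in P$ with $d(p,x)<2$. Then $a_p\in A(x,s)$ for all $s\in[2,3]$. So $\lambda(x)$ lies in $\Delta$ and is fixed by $a_p$. Now use (\ref{shrink}) and (\ref{delta}).
\end{proof}

\subsection{Pairs that share a parabolic element}
Let
$$S=\{(v,y)\in B\times X\mid\text{some parabolic element of }A(y,3)\text{ fixes }v\}.$$
The shared element need not be small at $y$, or anywhere else. Still, it has sublevel sets inside $E$, and we can start the flow from there.

\begin{lemma}\label{shared}
For every compact set $K\subset B\times X$ there is a continuous equivariant map $f:X\to X$ such that $\Phi_v^t(f(y))\in E$ for all $(v,y)\in S\cap\Gamma K$ and all $t\geq0$.
\end{lemma}
\begin{proof}
As $(v,y)$ ranges over $K$, the stabilizer of $v$ and the group $A(y,3)$ take finitely many values. So there is a finite set $\mathcal U$ of parabolic elements such that, for each $(v,y)\in S\cap K$, some $u\in\mathcal U\cap A(y,3)$ fixes $v$. By Lemma \ref{cocompact}, there is an $\eta>0$ such that
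$$D(u)=\{d_u\leq|u|+\eta\}\subset E$$
for all $u\in\mathcal U$, and hence for all conjugates of such $u$.

Let $K_X$ be the projection of $K$ to $X$. Choose a locally finite, $\Gamma$-invariant set $Q\subset X$ whose open unit balls cover $X$. For $q\in Q$ put
$$\mathcal U_q=A(q,4)\cap\{\gamma u\gamma^{-1}\mid u\in\mathcal U,\ \gamma\in\Gamma,\ d(q,\gamma K_X)\leq1\}.$$
This is a finite set of commuting elements, and it depends equivariantly on $q$. By Lemma \ref{projection} we can choose points $x_q$, equivariantly, with $x_q\in D(u)$ for all $u\in\mathcal U_q$. Let $f(y)$ be the center of mass of the points $x_q$ with weights $\max\{0,1-d(q,y)\}$. The map $f$ is continuous and equivariant.

Let $(v,y)\in S\cap K$, and let $u\in\mathcal U\cap A(y,3)$ fix $v$. Then $u\in\mathcal U_q$ whenever $d(q,y)<1$. Since $D(u)$ is closed and convex, it contains $f(y)$. By (\ref{shrink}) it also contains $\Phi_v^t(f(y))$.
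\end{proof}

\section{Proof of Theorem \ref{maintheorem}}\label{mainsection}
\subsection{Setup}
Fix a module $V$ and a degree $j>n$. All homology in this section has coefficients in $V$. Let
$$\mathcal H=H_j^\Gamma\big((X,E)\times(X,E)\big),$$
and let $\tau$ be the involution of $\mathcal H$ induced by exchanging the two factors. For $-1\leq r\leq n$, let $J_r\subset\mathcal H$ be the image of
$$H_j^\Gamma\big((L_r,L_r\cap U)\times(X,E)\big).$$
Clearly $J_{-1}=0$. The composite inclusion $E'\subset U\subset E$ is an equivariant homotopy equivalence, so $J_n=\mathcal H$.

\begin{proposition}\label{exchange}
For $0\leq r\leq n$ we have $J_r\subset\tau J_{r-1}$.
\end{proposition}

This gives $\mathcal H=J_n\subset\tau J_{n-1}\subset\dots\subset\tau^{n+1}J_{-1}=0$, which is Theorem \ref{maintheorem}. In the rest of the section we fix $r$ and prove the proposition.

\subsection{Vanishing modulo one subgroup}
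For a subgroup $G<\Gamma$ and $s\in[0,1]$, let
$$F_G^s=\left\{y\in X\ \middle|\ d(y,P)\geq1+s\ \text{ and }\ \rank\frac{A(y,4-s)}{A(y,4-s)\cap G}\geq r\right\}.$$
This set is closed and $G$-invariant. It shrinks when $s$ or $G$ grows.

\begin{lemma}\label{onegroup}
Let $s\geq0$ and $s'=s+r^2\delta\leq1$. Then for $q>n-r$ the map
$$H_q^G(X,X\setminus F_G^s)\to H_q^G(X,X\setminus F_G^{s'})$$
is zero.
\end{lemma}
\begin{proof}
By (\ref{duality}), we have to show that the restriction from $F_G^s/G$ to $F_G^{s'}/G$ is zero on $H_c^{<r}(\,\cdot\,;V')$. For $r=0$ there is nothing to prove.

Let $\mathcal I$ be the set of ordered $r$-tuples of commuting elements of $\Gamma$ that are independent modulo $G$. The group $G$ acts on $\mathcal I$ by conjugation. For $\mathbf a\in\mathcal I$, let $F^s_{\mathbf a}$ be the set of points $y$ such that
\begin{itemize}
\item $d(y,P)\geq1+s$, and
\item each entry of $\mathbf a$ equals $a_p$ for some $p\in P$ with $d(p,y)\leq4-s$.
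\end{itemize}
These sets form a locally finite, $G$-equivariant family of closed sets with union $F_G^s$. So we have the spectral sequence (\ref{mv}).

Consider a nonempty intersection $F^s_\alpha$, where $\alpha=(\mathbf a_0,\dots,\mathbf a_k)$. All the entries of all the tuples in $\alpha$ commute, by Proposition \ref{marks}. Since $a_{\gamma p}=\gamma a_p\gamma^{-1}$, any $\gamma\in\Gamma$ that commutes with all these entries preserves $F_\alpha^{s''}$ for every $s''$. This applies to the entries $a_1,\dots,a_r$ of $\mathbf a_0$. It also applies to $G_\alpha$, which consists of the elements of $G$ commuting with all the entries. Moreover, each $a_l$ moves the points of $F^s_\alpha$ by less than $\delta$, and the $\delta$-neighborhood of $F_\alpha^{s+l\delta}$ lies in $F_\alpha^{s+(l-1)\delta}$. So Lemma \ref{localvanishing} applies with $H=G_\alpha$ and $F_l=F_\alpha^{s+l\delta}$.

Thus increasing the parameter by $r\delta$ induces zero on $E_1^{k,i}$ for all $i<r$. In each total degree less than $r$ the spectral sequence has at most $r$ terms. By (F), increasing the parameter by $r^2\delta$ induces zero on $H_c^{<r}$.
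\end{proof}

\subsection{Assembly over the cone}
Let $\Omega\subset B_r\times X$ be the union of the three sets
$$\Delta_r\times X,\qquad S\cap(B_r\times X),\qquad B_r\times(U\cup L_{r-1}).$$

\begin{lemma}\label{assembly}
The map $H_j^\Gamma\big((B_r,\Delta_r)\times(X,E')\big)\to H_j^\Gamma(B_r\times X,\Omega)$ is zero.
\end{lemma}
\begin{proof}
Let $\sigma$ range over the simplices of $B_r$ that are not in $\Delta_r$, with their vertices ordered by rank. Let
$$\mathcal C=\bigoplus_\sigma\sigma\otimes C_*(X,E')$$
be the tensor product of the simplicial chains of $(B_r,\Delta_r)$ with the singular chains of $(X,E')$. The cross product is an equivariant quasi-isomorphism from $\mathcal C$ to the singular chains of $(B_r,\Delta_r)\times(X,E')$. Both are complexes of free $\Z\Gamma$-modules, so $\mathcal C\otimes_\Gamma V$ computes the source of our map. For $s\in[0,1]$ let
$$\mathcal C^s=\bigoplus_\sigma\sigma\otimes C_*(X,X\setminus F^s_{\Gamma_\sigma}).$$
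The sets $F^s_{\Gamma_\sigma}$ miss $E'$, and they shrink when $\sigma$ is replaced by a face. So $\mathcal C^s$ is a quotient complex of $\mathcal C$.

We check that $\sigma\times(X\setminus F^1_{\Gamma_\sigma})\subset\Omega$. Suppose $y\notin F^1_{\Gamma_\sigma}$ and $y\notin U$, and put $A=A(y,3)$. Then $A/(A\cap\Gamma_\sigma)$ has rank less than $r$. If $A\cap\Gamma_\sigma$ contains a parabolic element, then $\sigma\times\{y\}\subset S$. If not, then $A\cap\Gamma_\sigma\subset A^{ss}$, so $\rho(A)<r$ and $y\in L_{r-1}$. Therefore our map is induced by a composite
$$\mathcal C\to\mathcal C^0\to\mathcal C^1\to C_*(B_r\times X,\Omega).$$

Filter $\mathcal C^s\otimes_\Gamma V$ by $k=\dim\sigma$. In total degree $j$, the first page of the resulting spectral sequence consists of the groups
$$\bigoplus_{\substack{\sigma\bmod\Gamma\\ \dim\sigma=k}}H_{j-k}^{\Gamma_\sigma}(X,X\setminus F_{\Gamma_\sigma}^s),\qquad0\leq k\leq r.$$
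Here $j-k>n-r$. By Lemma \ref{onegroup}, increasing $s$ by $r^2\delta$ induces zero on all these groups. Since $(r+1)r^2\delta\leq1$, fact (F) shows that $\mathcal C^0\otimes_\Gamma V\to\mathcal C^1\otimes_\Gamma V$ is zero on $H_j$.
\end{proof}

\subsection{Proof of Proposition \ref{exchange}}
Take a class in $J_r$. Since $E'\subset E$ is an equivariant homotopy equivalence, we can represent it by a relative cycle $w$ of the pair $(L_r,L_r\cap U)\times(X,E')$. By Lemma \ref{collapse}, the chain $z=(\lambda\times\mathrm{id})w$ is a relative cycle of $(B_r,\Delta_r)\times(X,E')$. By Lemma \ref{assembly} we can write
$$z=\partial c+z',\qquad\text{with }z'\text{ supported in }\Omega.$$
Choose a compact set $K\subset B_r\times X$ such that $z$ and $z'$ are supported in $\Gamma K$. Let $f$ be the map given by Lemma \ref{shared}, and define an equivariant map
$$\Psi:B_r\times X\to X\times X,\qquad\Psi(v,y)=(\Phi_v^t(f(y)),y).$$
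We take $t$ large enough for the two uses of Lemma \ref{divergence} below.

\smallskip\noindent
{\bf The class of $\Psi z$ lies in $\tau J_{r-1}$.}
By Lemma \ref{divergence}, $\Psi$ sends $\Gamma K\cap(\Delta_r\times X)$ into $E\times X$. By Lemma \ref{shared}, it also sends $\Gamma K\cap S$ into $E\times X$. Hence $\Psi z$ is a relative cycle of $(X,E)\times(X,U)$, and $\Psi z'$ is supported in $(E\times X)\cup(X\times(U\cup L_{r-1}))$. So the class of $\Psi z$ is in the kernel of the second map in the sequence
\begin{multline*}
H_j^\Gamma\big((X,E)\times(L_{r-1},L_{r-1}\cap U)\big)\to H_j^\Gamma\big((X,E)\times(X,U)\big)\\
\to H_j^\Gamma\big((X,E)\times(X,U\cup L_{r-1})\big).
\end{multline*}
All the sets involved are open, so this sequence is exact by excision and the long exact sequence of a triple. The image of its first group in $\mathcal H$ is $\tau J_{r-1}$.

\smallskip\noindent
{\bf The cycles $w$ and $\Psi z$ represent the same class in $\mathcal H$.}
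The cycle $\Psi z$ is the image of $w$ under the map $(x,y)\mapsto(\Phi^t_{\lambda(x)}(f(y)),y)$. This map is joined to the inclusion by the two equivariant homotopies
$$(\Phi_{\lambda(x)}^{\theta t}(x),y)\qquad\text{and}\qquad(\Phi^t_{\lambda(x)}(x_\theta),y),\qquad\theta\in[0,1],$$
where $x_\theta$ is the geodesic from $x$ to $f(y)$. We have to check that they keep the support of $\partial w$ inside $(E\times X)\cup(X\times E)$. This is clear at the points with $y\in E'$. The remaining points of the support form the orbit of a compact subset of $U\times X$. On this orbit, the first coordinate stays in $E$ during the first homotopy by Lemma \ref{collapse}. It stays in $E$ during the second by Lemma \ref{divergence}, since the pairs $(\lambda(x),x_\theta)$ form the orbit of a compact subset of $\Delta\times X$ that does not depend on $t$.

\smallskip
This proves Proposition \ref{exchange}, and with it Theorem \ref{maintheorem}.\qed

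\section{The diagonal class (Proof of Theorems \ref{coretheorem} and \ref{fibretheorem})}\label{diagonal}
In this section cohomology has coefficients in $\Z/2$, unless other coefficients are shown.

\subsection{Cohomology supported near the diagonal}
Let $O_R\subset T\times T$ be the set of pairs with $d(x,y)>R$, and put
$$\mathcal D^i=\varinjlim_RH^i(T\times T,O_R).$$
The cohomology of a regular $\Gamma$-cover is the cohomology of the base with coefficients in the module $V$ of all functions $\Gamma\to\Z/2$. The complements of the sets $O_R/\Gamma$ are cofinal among the compact subsets of $(T\times T)/\Gamma$. So $\mathcal D^i=H_c^i((T\times T)/\Gamma;V)$, and Theorem \ref{maintheorem} says that $\mathcal D^i=0$ for $i<n$.

Now we bring in the involution $\tau$ that exchanges the two points. Fix an integer $N$ larger than all the dimensions in question. For a space or pair $Y$ with an involution, let $H_\tau^*(Y)$ be the cohomology of $(Y\times S^N)/\tau$, where $\tau$ acts antipodally on the sphere. This is a bundle over $\R P^N$ with fibre $Y$. Let $\mathcal D_\tau^i=\varinjlim_RH_\tau^i(T\times T,O_R)$. Since $\R P^N$ is a finite complex, the Serre spectral sequences pass to the limit and give
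$$H^k(\R P^N;\mathcal D^i)\implies\mathcal D_\tau^{k+i}.$$
It follows that
\begin{equation}\label{equivariant}
\mathcal D_\tau^i=0\ \text{ for }i<n,\qquad\text{and}\qquad\mathcal D_\tau^n\to\mathcal D^n\ \text{ is injective.}
\end{equation}

\subsection{The Thom class}
Let $W$ be a connected $m$-manifold without boundary. The cohomology of the pair $(W\times W,W\times W\setminus\diag)$ vanishes below degree $m$. In degree $m$ it is $\Z/2$, generated by the Thom class $u$ of the diagonal. If the fibres of a map $g:T\to W$ have diameter at most $R$, then $g\times g$ sends $O_R$ to the complement of the diagonal. So we get a class $(g\times g)^*u\in\mathcal D^m$.

\begin{proposition}\label{thom}
In this situation $m\geq n$. If $m=n$, then $(g\times g)^*u\neq0$ in $\mathcal D^n$.
\end{proposition}
\begin{proof}
By the Serre spectral sequence, $u$ extends uniquely to a class
$$u_\tau\in H_\tau^m(W\times W,W\times W\setminus\diag).$$
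Over a chart $\R^m\subset W$, the involution acts by $-1$ in the directions normal to the diagonal. So $u_\tau$ restricts there to the Thom class of the sum of $m$ copies of the tautological line bundle of $\R P^N$. Therefore, for any $p\in W$, its restriction to $\{(p,p)\}\times\R P^N$ is the top Stiefel--Whitney class of this sum. This is the nonzero element of $H^m(\R P^N)$.

Fix $x\in T$. For every large $R$, the class $(g\times g)^*u_\tau\in H^m_\tau(T\times T,O_R)$ has the same nonzero restriction to $\{(x,x)\}\times\R P^N$. So it is nonzero in $\mathcal D^m_\tau$. Both statements now follow from (\ref{equivariant}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibretheorem}]
Replace $W$ by the component containing $g(T)$, attach an open collar if it has boundary, and apply Proposition \ref{thom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coretheorem}]
Suppose the inclusion $\overline M\to M$ is homotopic to a map that misses $\overline M$. Lift the homotopy to $g_\theta:T\to X$, where $g_0$ is the inclusion. Then $g_1(T)\cap T=\emptyset$. Since $\overline M$ is compact, there is an $R$ with $d(x,g_\theta(x))\leq R$ for all $x$ and $\theta$. So $g_\theta\times g_0$ is a homotopy of maps of pairs
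$$(T\times T,O_R)\to(X\times X,X\times X\setminus\diag).$$
At $\theta=1$ the whole image misses the diagonal. Hence $(g_0\times g_0)^*u=0$, which contradicts Proposition \ref{thom} with $W=X$.
\end{proof}

\section{Questions}\label{questions}
\subsection{Short closed geodesics}
Apart from giving tameness, the lower bound on lengths of closed geodesics is used only in (\ref{delta}), to make the elements $a_p$ parabolic. Without it, the groups $A(y,s)$ can be nontrivial and have parabolic rank zero. This happens in Gromov's graph manifolds of infinite type \cite{G}. One would then like to count small semisimple elements in the rank. The obstacle is Lemma \ref{shared}: a long product of such elements may have a minset that reaches $T$, and then it has no sublevel set in $E$.

\begin{question}
Let $M$ be a complete, finite volume manifold with $-1\leq K\leq0$ and finitely generated fundamental group. Is there a positive lower bound for the lengths of its closed geodesics?
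\end{question}
A positive answer would remove the extra hypothesis from our answer to Question \ref{mainquestion} and from Theorem \ref{coretheorem}.

\subsection{Recovering the boundary}
Theorem \ref{actiontheorem} recovers the dimension of $M$ from its fundamental group. One cannot always recover the boundary, as the once punctured torus and the thrice punctured sphere show.

\begin{question}
Let $M$ and $M'$ be complete, finite volume manifolds of dimension at least three with $-1\leq K<0$. Is every isomorphism $\pi_1M\to\pi_1M'$ induced by a proper homotopy equivalence?
\end{question}

\end{document}
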